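\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\bf Remark}}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\n}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\capa}{\operatorname{Cap}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Solvability and removable sets for the parabolic $p$-Laplacian equation
with absorption via parabolic nonlinear potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all finite measures $\mu$ for which
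$u_t-\Delta_pu+|u|^{q-1}u=\mu$ is solvable, and all removable compact sets,
for every $p>1$ and $q>\max\{1,p-1\}$. The criteria are given by an anisotropic
Sobolev capacity and by a nonlinear parabolic potential.
\end{abstract}

\section{Introduction and main results}

This paper extends to the parabolic $p$-Laplacian the theorem of Baras and
Pierre \cite{BP} on the semilinear heat equation
\[
u_t-\Delta u+|u|^{q-1}u=\mu .
\]
That theorem says that a solution exists precisely when $\mu$ does not charge
the sets of zero $W^{2,1}_{q'}$-capacity, and that these sets are precisely the
removable ones. For point singularities the critical exponent $q=p-1+\frac pN$
is classical, see \cite{BF} for $p=2$ and \cite{KV} for $p>2$. For general
measures and $p\neq2$ we know only of partial results. Measures vanishing on the
sets of zero parabolic $p$-capacity are treated in \cite{PPP}. Bidaut-V\'eron and
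Nguyen gave sufficient conditions for measures controlled by a time-independent
one \cite{BN1}, and for general measures when $p>2$ \cite{BN2}. For the
stationary equation the necessary condition of \cite{B} and the sufficient
condition of \cite{BNV} involve different capacities, and the necessity of the
latter is conjectured in \cite[Section 5.1]{BN1}. In potential theory, the upper
estimate of Kilpel\"ainen and Mal\'y \cite{KiMa} was carried over to
time-dependent measures by Liskevich, Skrypnik and Sobol \cite{LSS}, and Avelin
and Parviainen \cite{AP} recently proved the Wiener criterion. What obstructs a
Baras--Pierre theorem for $p\ne2$ is that linear duality is lost, and that the
shape of the natural cylinders changes with the size of the solution.

Our purpose is to give necessary and sufficient conditions for solvability and
for removability. They hold for all $p>1$, for signed measures and solutions, and
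for operators with measurable coefficients. For $p=2$ the capacity below is the
one of \cite{BP}.

Let $\Om\subset\R^N$, $N\ge1$, be bounded and open, and let $p>1$ and
$q>\max\{1,p-1\}$. We study the equation
\begin{equation}\label{eq}
u_t-\dv A(x,t,\n u)+|u|^{q-1}u=\mu\quad\text{in }\Om_T:=\Om\times(0,T).
\end{equation}
Here $\mu$ is a finite signed Radon measure on $\Om_T$, and $A$ is a
Carath\'eodory function such that, for a.e.\ $z=(x,t)$ and all $\xi\ne\xi'$,
\begin{equation}\label{str}
\begin{gathered}
A(z,\xi)\cdot\xi\ge c_0|\xi|^p,\qquad |A(z,\xi)|\le c_1|\xi|^{p-1},\\
(A(z,\xi)-A(z,\xi'))\cdot(\xi-\xi')>0,
\end{gathered}
\end{equation}
with $c_0,c_1>0$. We write $A(\n u)=A(z,\n u)$ and $g(u)=|u|^{q-1}u$, denote by
$T_k$ the truncation at the levels $\pm k$, and omit $dx\,dt$ in double integrals.

We first fix the notion of solution. Let $D\subset\Om_T$ be open. A function
$u\in L^q_{loc}(D)$ is called \emph{admissible} in $D$ if
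$\n T_ku\in L^p_{loc}(D)$ for all $k>0$, if the gradient $\n u$ defined by these
truncations satisfies $|\n u|^{p-1}\in L^1_{loc}(D)$, and if there is a Radon
measure $\Lambda\ge0$ on $D$ such that
\begin{equation}\label{ent}
\iint\big\{S''(u)A(\n u)\cdot\n u\,\theta+S'(u)A(\n u)\cdot\n\theta-S(u)\theta_t\big\}
\le\int\theta\,d\Lambda
\end{equation}
for all $0\le\theta\in C^1_c(D)$ and all even convex $S\in C^2(\R)$ with $S(0)=0$,
$|S'|\le1$ and $S''$ bounded. A \emph{solution} of \eqref{eq} is a function
admissible in $\Om_T$ for which
\begin{equation}\label{dist}
\iint\big\{-u\theta_t+A(\n u)\cdot\n\theta+g(u)\theta\big\}=\int\theta\,d\mu,
\qquad\theta\in C_c^1(\Om_T).
\end{equation}
It solves the \emph{Cauchy--Dirichlet problem} if, in addition, $|u|^q$ and
$|\n u|^{p-1}$ are in $L^1(\Om_T)$, $T_ku\in L^p(0,T;W^{1,p}_0(\Om))$ for all $k$,
and \eqref{dist} holds for $\theta\in C^1_c(\Om\times[0,T))$. By mollification,
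the test functions in \eqref{ent} and \eqref{dist} may be taken Lipschitz.

Condition \eqref{ent} only records that the equation can be tested with
$S'(u)\theta$. It holds for limits of approximations (Lemma \ref{comp}). By
mollification and Fatou's lemma it also holds whenever the distributions
$\partial_tT_ku-\dv A(\n T_ku)$ are measures bounded locally uniformly in $k$, as
in the renormalized formulation of \cite{PPP}.

For $\mu=0$ we use the usual energy class as well. A \emph{weak solution} in $D$
is a function $u\in L^{q+1}_{loc}(D)$ with $\n u\in L^p_{loc}(D)$ which satisfies
\eqref{dist} with $\mu=0$ for all $\theta\in C^1_c(D)$.

\medskip

{\bf Capacity and potential.} Put $s:=\frac q{q+1-p}$ and $J:=(I-\Delta_x)^{p/2}$.
For $\varphi\in C_c^\infty(\R^{N+1})$ and compact $K\subset\R^{N+1}$ define
\begin{equation}\label{cap}
\|\varphi\|:=\|\varphi_t\|_{L^{q'}}+\|J\varphi\|_{L^s},\qquad
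\capa(K):=\inf\{\|\varphi\|:\varphi\ge\one_K\}.
\end{equation}
Thus one time derivative and $p$ space derivatives are measured with different
exponents. The capacity is monotone and subadditive. We call a measure
\emph{diffuse} if its total variation vanishes on all compact sets of zero capacity.

For $k,\rho>0$ let
\[
Q^k_\rho(z):=B_\rho(x)\times(t-k^{2-p}\rho^p,\,t+k^{2-p}\rho^p),
\]
and set $k_j:=2^j$, $\rho_j:=k_j^{-(q+1-p)/p}$. For a finite measure $\nu\ge0$ we
define, with $\sup\emptyset=0$,
\begin{equation}\label{pot}
\begin{gathered}
R^\nu_j(z):=\sup\big\{\rho\in(0,\rho_j]:\ \nu(Q^{k_j}_\rho(z))>k_j\rho^N\big\},\\
V^\nu(z):=\sum_{j=1}^\infty\Big(\frac{R^\nu_j(z)}{\rho_j}\Big)^p .
\end{gathered}
\end{equation}
These functions are lower semicontinuous. The test $\nu(Q^k_\rho)>k\rho^N$ is the
one behind the potential of \cite{LSS}: for $p>2$ the quantity $D_p(\rho)$ of that
paper is comparable to the supremum of the $k$ which pass it. A similar test, with
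a capacity in place of $\nu$, appears in \cite{AP}.

\medskip

We denote by $\mu^{(n)}$ the convolution of $\mu$, extended by zero, with a
standard even mollifier at scale $1/n$. Our results are the following two theorems.

\begin{theorem}\label{main}
For a finite signed measure $\mu$ on $\Om_T$ the following are equivalent.
\begin{enumerate}
\item[(i)] Equation \eqref{eq} has a solution.
\item[(ii)] The Cauchy--Dirichlet problem for \eqref{eq} has a solution.
\item[(iii)] $|\mu|(K)=0$ for every compact $K$ with $\capa(K)=0$.
\item[(iv)] $V^{|\mu|}<\infty$ almost everywhere with respect to $|\mu|$.
\end{enumerate}
Moreover, let $\mu$ be arbitrary and let $u_n$ be the finite energy solutions of
the Cauchy--Dirichlet problem with data $\mu^{(n)}$. Then $(u_n)$ is relatively
compact in $L^1(\Om_T)$, and each of its limit points solves the Cauchy--Dirichlet
problem with $\mu$ replaced by its restriction to $\{V^{|\mu|}<\infty\}$.
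\end{theorem}

\begin{theorem}\label{rem}
Let $K\subset\Om_T$ be a compact set of Lebesgue measure zero. Every weak solution
in $\Om_T\setminus K$ is a weak solution in $\Om_T$ if and only if $\capa(K)=0$.
\end{theorem}

No growth condition near $K$ is imposed in Theorem \ref{rem}. The proofs use
neither pointwise estimates nor a Harnack inequality, which is why the range
$p\le\frac{2N}{N+1}$ is included. For existence we combine one step of the
De~Giorgi and Kilpel\"ainen--Mal\'y iteration, in the form used in \cite{LSS}, with
a level set argument in the spirit of \cite{MW}. Coverings by cylinders that depend
on the level go back to \cite{KL,AM}. The compactness argument follows \cite{BG},
and the approximation of diffuse measures follows \cite{FP,BP}. The main new step
concerns necessity and removability. We replace a capacitary test function by a sum
of powers of distance functions, one for each level, and estimate the gradient term
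against each summand by an energy inequality at that level. This avoids the loss
of exponent that occurs when a single weight is used, as in \cite{B}.

\begin{corollary}\label{cor}
Let $\omega$ be a finite signed measure on $\Om$, let $0<t_0<T$, and let
$C_{\alpha,a}$ denote the Bessel capacity in $\R^N$.
\begin{enumerate}
\item[(a)] For $\mu=\omega\otimes\delta_{t_0}$, equation \eqref{eq} is solvable if
and only if $\omega$ does not charge the sets of zero $C_{\alpha,a}$-capacity, where
$\alpha=\frac p{q+2-p}$ and $a=\frac{q+2-p}{q+1-p}$.
\item[(b)] For $\mu=\omega\otimes dt$ the same holds with $\alpha=p$ and
$a=\frac q{q+1-p}$.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The corollary is a computation of $V^{|\mu|}$. At $\mu$-almost every point,
and for large $j$, the test in \eqref{pot} reads $k_j<b(\rho)$, where
\[
b(\rho)=\rho^{-N}|\omega|(B_\rho(x))\ \text{ in (a)},\qquad
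b(\rho)=\big(2\rho^{p-N}|\omega|(B_\rho(x))\big)^{\frac1{p-1}}\ \text{ in (b)}.
\]
Sum $k_j^{q+1-p}\rho^p$ over the pairs $(j,\rho)$ which pass the test, with
$\rho\le\rho_j$ dyadic, in either order. This shows that $V^{|\mu|}<\infty$ exactly
when $\sum_\rho\min\{1,\rho^pb(\rho)^{q+1-p}\}<\infty$, that is, when
\[
\int_0^1\Big(\frac{|\omega|(B_\rho(x))}{\rho^{N-\alpha a}}\Big)^{\frac1{a-1}}\frac{d\rho}\rho<\infty .
\]
This holds $|\omega|$-a.e.\ if and only if $\omega$ does not charge the sets of
zero $C_{\alpha,a}$-capacity, see \cite[Sections 4.5 and 6.3]{AH}.
\item In case (a) the solution we construct vanishes for $t<t_0$, so (a) describes
the possible initial measures. A Dirac mass is allowed if and only if
$q<p-1+\frac pN$.
\item A renormalized solution of the stationary equation is a time-independent
solution of \eqref{eq}. Hence (b) confirms the conjecture of \cite{BN1} quoted
above when $q>\max\{1,p-1\}$.
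\item The last assertion of Theorem \ref{main} is the general form of the
disappearance of a Dirac mass discovered in \cite{BF}. We make no claim about
uniqueness of solutions.
\end{enumerate}
\end{remark}

Theorem \ref{main} is proved in Section \ref{s2} and Theorem \ref{rem} in
Section \ref{s3}.

\section{Proof of Theorem \ref{main}}\label{s2}

Fix $\lambda\in(0,1)$ and $m>p$ such that
\begin{equation}\label{par}
r:=(1+\lambda)(p-1)<q,\qquad m-1\ge\frac mq,\qquad m-p\ge\frac{mr}q .
\end{equation}
The letter $\g$ denotes positive constants determined by $N,p,q,c_0,c_1$, by these
choices, and by the fixed smooth cut-off functions in use. The total mass of a
measure $\nu$ is written $|\nu|(\R^{N+1})$.

The cylinders $Q^k_\rho(z)$ are the balls of the metric
\[
\operatorname{dist}_k(z,z'):=\max\big\{|x-x'|,\,(k^{p-2}|t-t'|)^{1/p}\big\},
\]
and $|Q^k_\rho|=2|B_1|k^{2-p}\rho^{N+p}$. For each fixed $k$ we can therefore use
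Vitali's lemma: a family of such balls with bounded radii has a countable disjoint
subfamily whose five-fold enlargements cover its union. By $Mh(z)$ we denote the
supremum of the averages of $|h|$ over all open cylinders $B\times I$ containing
$z$. The function $Mh$ is lower semicontinuous. The operator $M$ is bounded on $L^a$
for $a>1$, being dominated by the composition of the maximal operators in $x$ and in $t$.

For $f\in L^\infty(\Om_T)$ the theory of monotone operators \cite[Chapter 2]{Lions}
gives a unique
\[
u\in C([0,T];L^2(\Om))\cap L^p(0,T;W^{1,p}_0(\Om))\cap L^{q+1}(\Om_T)
\]
solving \eqref{eq} with $\mu=f$ and $u(0)=0$. We call it the \emph{regular solution}
with datum $f$. Let $v$ be the regular solution with datum $\tilde f$. Testing the
difference of the equations with $T_k(u-v)$ gives
\begin{equation}\label{trunc}
\iint_{\{|u-v|<k\}}(A(\n u)-A(\n v))\cdot\n(u-v)\le k\|f-\tilde f\|_{L^1}.
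\end{equation}
Testing with $k^{-1}T_k(u-v)\theta$ and letting $k\to0$ gives, for every Lipschitz
$\theta\ge0$ on $\overline{\Om_T}$,
\begin{equation}\label{kato}
\iint|g(u)-g(v)|\theta\le\iint\big\{|f-\tilde f|\theta+|u-v||\theta_t|
+|A(\n u)-A(\n v)||\n\theta|\big\}.
\end{equation}

The first two lemmas concern regular solutions. For a measure $\sigma\ge0$ put
\[
\mathcal N_k\sigma(z):=\sup_{\rho>0}\rho^{-N}\sigma(Q^k_\rho(z)).
\]

\begin{lemma}\label{level}
Let $u$ be the regular solution with datum $f$, and let $\sigma=|f|\one_{\Om_T}dx\,dt$.
Then, for all $\eps\in(0,1)$ and $L>0$,
\[
\iint_{\{|u|>4L\}}|u|^q\le\g\eps^{\frac pN}\iint_{\{|u|>L\}}|u|^q
+\g\int_L^\infty k^{q-1}\big|\{\mathcal N_k\sigma>2^{-N-2}\eps k\}\big|\,dk .
\]
\end{lemma}

\begin{proof}
Extend $u$ by zero to $\R^{N+1}$. Fix $k>0$ and set
\[
w:=\Big(\frac{|u|}k-1\Big)_+,\qquad
F(z,\rho):=\frac1{|Q^k_\rho|}\iint_{Q^k_\rho(z)}(w+w^r)+\frac{\sigma(Q^k_\rho(z))}{k\rho^N}.
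\]
We claim that
\begin{equation}\label{DG}
|\{|u|>2k\}\cap Q^k_\rho(z)|\le\g F(z,2\rho)^{1+\frac pN}|Q^k_\rho|.
\end{equation}
Dividing $u$ by $k$, $x$ by $\rho$ and $t$ by $k^{2-p}\rho^p$ preserves \eqref{str},
the sign of the absorption and the value of $F$. So we may assume $k=\rho=1$.

Let $\chi\in C_c^\infty(Q^1_2(z))$, $0\le\chi\le1$, be equal to $1$ on $Q^1_1(z)$.
Put $\phi(w)=1-(1+w)^{-\lambda}$ and $\Phi(w)=\int_0^w\phi$. The function
$\operatorname{sign}(u)\phi(w)\chi^p$ vanishes where $|u|\le1$, so it is a legitimate
test function even if $Q^1_2(z)$ is not contained in $\Om_T$. We drop the absorption
term and apply Young's inequality to obtain
\[
\sup_t\int\Phi(w)\chi^pdx+\iint\phi'(w)|\n w|^p\chi^p
\le\g\iint_{Q^1_2(z)}\big(\Phi(w)+\phi^p(\phi')^{1-p}\big)+\g\sigma(Q^1_2(z)).
\]
Here $\g^{-1}\min\{w,1\}^2\le\Phi(w)\le w$ and $\phi^p(\phi')^{1-p}\le\g(w+w^r)$.
Hence $y:=\min\{w,1\}\chi^p$ satisfies
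\[
\sup_t\int y^2dx+\iint|\n y|^p\le\g F(z,2).
\]
Now \eqref{DG} follows from the embedding \cite[Chapter I, Proposition 3.1]{DiB}
\[
\iint y^{\frac{p(N+2)}N}\le\g\Big(\sup_t\int y^2dx\Big)^{\frac pN}\iint|\n y|^p .
\]

The function $F(z,\cdot)$ is continuous and tends to $0$ at infinity, uniformly in
$z$. At almost every point of $\{|u|>2k\}$ its lower limit at $0$ exceeds $1$. For
such $z$ let $\rho(z)$ be the largest radius with $F(z,\rho)=\eps$. Vitali's lemma
gives disjoint cylinders $Q_i=Q^k_{\rho(z_i)}(z_i)$ whose five-fold enlargements
cover almost all of $\{|u|>2k\}$. Since $F(z_i,10\rho(z_i))\le\eps$, \eqref{DG} yields
\[
|\{|u|>2k\}|\le\g\eps^{1+\frac pN}\sum_i|Q_i|.
\]
For each $i$, one of the two terms of $F(z_i,\rho(z_i))$ is at least $\eps/2$. If it
is the first, then $\eps|Q_i|\le2\iint_{Q_i}(w+w^r)$. If it is the second, then
$\mathcal N_k\sigma\ge2^{-N-1}\eps k$ on $Q_i$. Therefore
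\[
|\{|u|>2k\}|\le\g\eps^{\frac pN}\iint(w+w^r)+\g|\{\mathcal N_k\sigma>2^{-N-2}\eps k\}|.
\]
Multiply by $k^{q-1}$ and integrate over $k>L$. Since $q>\max\{1,r\}$, we have
$\int_L^\infty k^{q-1}(w+w^r)\,dk\le\g|u|^q\one_{\{|u|>L\}}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{comp}
Let $u_n$ be the regular solutions with data $\mu^{(n)}$. Every subsequence has a
further subsequence along which $u_n\to u$ and $A(\n u_n)\to A(\n u)$, both a.e.\ and in
$L^1(\Om_T)$. The limit is admissible in $\Om_T$ with $\Lambda=|\mu|$, belongs to
$L^q(\Om_T)$, and satisfies $T_ku\in L^p(0,T;W_0^{1,p}(\Om))$ for all $k$.
\end{lemma}

\begin{proof}
Let $C$ denote constants independent of $n$ and $k$. By \eqref{trunc} and \eqref{kato}
with $v=0$ and $\theta=1$,
\[
\iint|u_n|^q\le C,\qquad\iint|\n T_ku_n|^p\le Ck .
\]
If $H$ is smooth, $H(0)=0$ and $H'$ has compact support, then $H(u_n)$ is bounded in
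$L^p(0,T;W^{1,p}_0)$ and $\partial_tH(u_n)$ is bounded in $L^{p'}(0,T;W^{-1,p'})+L^1$.
By \cite[Corollary 4]{Simon}, $H(u_n)$ is relatively compact in $L^1$. Together with
the $L^q$ bound this gives a subsequence converging a.e.\ and in $L^1$.

Next, $|\{|\n u_n|>a\}|\le Cka^{-p}+Ck^{-q}$. The choice $k=a^{p/(q+1)}$ gives the
bound $Ca^{-pq/(q+1)}$. As $\frac{pq}{q+1}>p-1$, the functions $|\n u_n|^{p-1}$ are
uniformly integrable. For $a>\eps>0$ let $e(z)$ be the minimum of
$(A(z,\xi)-A(z,\xi'))\cdot(\xi-\xi')$ over $|\xi|,|\xi'|\le a$, $|\xi-\xi'|\ge\eps$.
Then $e>0$ a.e. By \eqref{trunc}, the integral of $e$ over the set
\[
\{|\n u_n|\le a,\ |\n u_l|\le a,\ |\n u_n-\n u_l|\ge\eps,\ |u_n-u_l|<k\}
\]
is at most $Ck$. So the measure of this set tends to $0$ with $k$, uniformly in $n,l$.
It follows that $\n u_n$ is a Cauchy sequence in measure. Its limit is $\n u$, because
$T_ku_n\to T_ku$ weakly in $L^p(0,T;W^{1,p}_0)$. Vitali's convergence theorem gives
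the convergence of $A(\n u_n)$.

Finally, $S'(u_n)g(u_n)\ge0$, so $u_n$ satisfies \eqref{ent} with $\Lambda=|\mu|^{(n)}$.
We pass to the limit, using Fatou's lemma in the first term.
\end{proof}

The next proposition takes the place of the duality argument of \cite{BP}.

\begin{proposition}\label{key}
Let $K$ be compact, $\capa(K)=0$, and let $U$ be open with $K\subset U\Subset\Om_T$.
There are Lipschitz functions $\vartheta_i$ with compact support in $U$ such that
$0\le\vartheta_i\le1$, $\vartheta_i=1$ near $K$, $\vartheta_i\to0$ a.e.,
$\n\vartheta_i\to0$ in $L^p$, and
\begin{equation}\label{small}
\iint\big(|u||\partial_t\vartheta_i|+|\n u|^{p-1}|\n\vartheta_i|\big)\to0
\end{equation}
for every $u$ admissible in $\Om_T\setminus K$ with
$\iint_{U\setminus K}(|u|^q+|\n u|^{p-1})+\Lambda(U\setminus K)<\infty$.
\end{proposition}

We prepare its proof by two lemmas. Given open sets $E_j\subset\R^{N+1}$, $j\ge1$, of
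finite measure, we always write
\begin{equation}\label{psi}
d_j(z):=\operatorname{dist}_{k_j}(z,\R^{N+1}\setminus E_j),\qquad
\psi_j:=\min\{1,(d_j/\rho_j)^p\}.
\end{equation}
The function $d_j$ is $1$-Lipschitz in $x$. The function $d_j^p$ is
$k_j^{p-2}$-Lipschitz in $t$, being an infimum of such functions. Since
$\rho_j^{-p}=k_j^{q+1-p}$, it follows that $\psi_j$ is Lipschitz and, almost everywhere,
\begin{equation}\label{dpsi}
|\partial_t\psi_j|\le k_j^{q-1}\one_{E_j},\qquad
|\n\psi_j|^p\le p^pk_j^{q+1-p}\psi_j^{p-1}\one_{E_j}.
\end{equation}
With $\ell(z):=\sup\{k_j:z\in E_j\}$ we also have, for every $a>0$,
\begin{equation}\label{ell}
\sum_jk_j^a\one_{E_j}\le\frac{\ell^a}{1-2^{-a}},\qquad\iint\ell^q\le\sum_jk_j^q|E_j|.
\end{equation}

\begin{lemma}\label{chain}
There is $\varkappa=\varkappa(N,p,q)\in(0,1)$ with the following property. If $K$ is
compact, $\capa(K)=0$ and $\delta>0$, then there are open sets
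$E_1\supset E_2\supset\dots$, empty from some index on, such that
\[
\sum_{j\ge1}k_j^q|E_j|\le\delta\qquad\text{and}\qquad\sum_{j\ge1}\psi_j\ge\varkappa\ \text{ on }K.
\]
\end{lemma}

\begin{proof}
Take $\varphi\ge\one_K$ with $\|\varphi\|$ small, and put
\[
E_j:=\{M\varphi_t>k_j^{q-1}\}\cup\{M(J\varphi)>k_j^{q+1-p}\}.
\]
These sets are open and decreasing, and they are eventually empty because $\varphi_t$
and $J\varphi$ are bounded. By the maximal theorem,
$\sum k_j^q|E_j|\le\g(\|\varphi_t\|_{q'}^{q'}+\|J\varphi\|_s^s)$, which is at most
$\delta$ if $\|\varphi\|$ is small enough.

Let $\phi$ be a Schwartz function on $\R^N$ whose Fourier transform has compact support
and equals $1$ near the origin, and let $\phi_\rho=\rho^{-N}\phi(\cdot/\rho)$. Fix
$z=(x,t)\in K$ and set
\[
\Pi(\rho,\tau):=\frac12\int_{-1}^1(\phi_\rho*\varphi)(x,t+\tau a)\,da .
\]
We have $\rho\,\partial_\rho(\phi_\rho*\varphi)=\rho^{p-N}\kappa_\rho(\cdot/\rho)*J\varphi$, where
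\[
\hat\kappa_\rho(\xi)=(\rho^2+|\xi|^2)^{-p/2}\,\xi\cdot\n\hat\phi(\xi).
\]
These symbols are supported in a fixed annulus and their derivatives are bounded
uniformly in $\rho>0$. So $|\kappa_\rho(y)|\le\g(1+|y|)^{-N-1}$. Splitting the
convolutions over dyadic annuli, we find that
\begin{equation}\label{dPi}
|\rho\,\partial_\rho\Pi|\le\g\rho^pk_j^{q+1-p},\qquad|\partial_\tau\Pi|\le\g k_j^{q-1},
\end{equation}
whenever $\overline{B_\rho(x)}\times[t-\tau,t+\tau]$ contains a point outside $E_j$.
This is so if $\rho\ge d_j$ and $\tau\ge k_j^{2-p}d_j^p$, where $d_j=d_j(z)$.

Let $\Pi_j(\rho):=\Pi(\rho,k_j^{2-p}\rho^p)$ and $\Pi_j(0):=\varphi(z)$. By \eqref{dPi},
\begin{equation}\label{Pij}
|\Pi_j(\rho)-\Pi_j(d_j)|\le\g k_j^{q+1-p}\rho^p\qquad\text{for }\rho\ge d_j .
\end{equation}
Since $E_{j+1}\subset E_j$ and $\operatorname{dist}_{k_{j+1}}\le2\operatorname{dist}_{k_j}$,
we have $d_{j+1}\le2d_j$. The quantities $\Pi_j(2d_j)$ and $\Pi_{j+1}(2d_j)$ differ only
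in the value of $\tau$, which is $2^pk_j^{2-p}d_j^p$ and $4k_j^{2-p}d_j^p$, respectively.
By \eqref{dPi} their difference is at most $\g k_j^{q+1-p}d_j^p$. Applying \eqref{Pij}
for $j$ and for $j+1$ with $\rho=2d_j$, we obtain
\[
|\Pi_j(d_j)-\Pi_{j+1}(d_{j+1})|\le\g(d_j/\rho_j)^p .
\]
For large $j$ we have $d_j=0$ and $\Pi_j(d_j)=\varphi(z)\ge1$.

It remains to estimate the first term of this chain. Fix $\bar\rho=\bar\rho(N,p,q)$ so
that the right hand side of \eqref{Pij} is at most $\frac14$ for $j=1$, $\rho=\bar\rho$.
If $\|\varphi\|$ is small, then $d_1\le\bar\rho$ because $|E_1|$ is small, and
$|\Pi_1(\bar\rho)|\le\g\|\varphi\|_{L^s}\le\g\|J\varphi\|_{L^s}\le\frac14$. Hence
$|\Pi_1(d_1)|\le\frac12$, and $\frac12\le\g\sum_j(d_j/\rho_j)^p$. Either some
$\psi_j(z)$ equals $1$, or this sum equals $\sum_j\psi_j(z)$. The lemma follows.
\end{proof}

Let $K$ and $U$ be as in Proposition \ref{key}. Fix $\chi,\zeta\in C_c^\infty(U)$ with
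values in $[0,1]$ such that $\chi=1$ near $K$ and $\zeta=1$ near $\supp\chi$. For
$\delta\in(0,1)$ take the sets of Lemma \ref{chain} and put
\begin{equation}\label{eta}
\Psi:=\frac2\varkappa\sum_{j\ge1}\psi_j,\qquad\eta:=(\zeta-\Psi)_+ .
\end{equation}
Then $\eta$ is Lipschitz, has compact support in $U\setminus K$, and equals $\zeta$
outside $E_1$. For $k>0$ let $S_k$ be the even function defined by
\[
S_k(0)=S_k'(0)=0,\qquad S_k''(v)=\frac\lambda k\Big(1+\frac{|v|}k\Big)^{-1-\lambda}.
\]
It satisfies $|S_k'|\le1$ and $0\le S_k(v)\le|v|$.

\begin{lemma}\label{grad}
Let $u$ be admissible in $\Om_T\setminus K$, and let $Y=\iint|u|^q\eta^m$ and
$Z=\int\eta^md\Lambda$. With $\g$ and $\alpha>0$ independent of $\delta$ and $u$,
\begin{equation}\label{g1}
\iint\big(|u||\eta_t|+|\n u|^{p-1}|\n\eta|\big)\eta^{m-1}+\iint S_1''(u)|\n u|^p\eta^m
\le\g\big(1+Z+Y^{\frac{\max\{1,r\}}q}\big),
\end{equation}
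\begin{equation}\label{g2}
\iint\big(|u||\Psi_t|+|\n u|^{p-1}|\n\Psi|\big)\eta^{m-1}\le\g\delta^\alpha(1+Y+Z).
\end{equation}
\end{lemma}

\begin{proof}
Put $b_j=|\n\psi_j|$ for $j\ge1$. We add a level $j=0$ by setting $k_0=1$,
$E_0=\supp\zeta$, $\psi_0\equiv1$ and $b_0=|\n\zeta|$. Then, for all $j\ge0$,
\begin{equation}\label{bj}
b_j^p\le\g k_j^{q+1-p}\psi_j^{p-1}\one_{E_j}.
\end{equation}
Moreover $|\n\eta|\le\g\sum_{j\ge0}b_j$ and $|\eta_t|\le\g\sum_{j\ge0}k_j^{q-1}\one_{E_j}$.
The same bounds hold for $\Psi$, with sums over $j\ge1$. Define
\[
X_j=\iint|\n u|^{p-1}b_j\eta^{m-1},\qquad P_j=\iint_{E_j}|u|k_j^{q-1}\eta^{m-1},
\]
\[
G_j=\iint S_{k_j}''(u)|\n u|^p\psi_j\eta^m,\qquad
H_j=\iint_{E_j}k_j^q\Big(1+\frac{|u|}{k_j}\Big)^r\eta^{m-p}.
\]
Let $X,P,G,H$ be the sums over $j\ge0$, and $X',P',H'$ the sums over $j\ge1$. Only
finitely many terms are nonzero, and $X,P,H$ are finite.

Use \eqref{ent} with $S=S_{k_j}$ and $\theta=\psi_j\eta^m$, and sum over $j\ge0$. On
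$\{\eta>0\}$ we have $\sum_{j\ge0}\psi_j\le2$. Therefore
\[
\sum_j|\n(\psi_j\eta^m)|\le\g\eta^{m-1}\sum_jb_j,\qquad
\sum_j|\partial_t(\psi_j\eta^m)|\le\g\eta^{m-1}\sum_jk_j^{q-1}\one_{E_j},
\]
and we obtain
\begin{equation}\label{G}
G\le\g(X+P+Z).
\end{equation}
It is important here that $\Lambda$ is counted only once, and not once for each level.

By \eqref{bj},
\[
S''_{k_j}(u)^{1-p}\,b_j^p\,\psi_j^{1-p}\le\g k_j^q\Big(1+\frac{|u|}{k_j}\Big)^r\one_{E_j}
\quad\text{on }\{\psi_j>0\},
\]
while $b_j=0$ a.e.\ on $\{\psi_j=0\}$. H\"older's inequality, first for integrals and
then for sums, gives
\begin{equation}\label{X}
X\le\g G^{\frac1{p'}}H^{\frac1p},\qquad X'\le\g G^{\frac1{p'}}(H')^{\frac1p}.
\end{equation}
By \eqref{ell}, \eqref{par} and H\"older's inequality,
\begin{equation}\label{H}
\begin{gathered}
H'\le\g\iint\big(\ell^q+|u|^r\ell^{q-r}\eta^{m-p}\big)\le\g\big(\delta+Y^{\frac rq}\delta^{1-\frac rq}\big),\\
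P'\le\g\iint|u|\ell^{q-1}\eta^{m-1}\le\g Y^{\frac1q}\delta^{1-\frac1q}.
\end{gathered}
\end{equation}
In the same way $H_0\le\g(1+Y^{r/q})$ and $P_0\le\g Y^{1/q}$. From \eqref{G}, \eqref{X}
and Young's inequality, $X\le\frac12(X+P+Z)+\g H$. Hence
\[
X+P+G\le\g(P+H+Z)\le\g\big(1+Z+Y^{\frac{\max\{1,r\}}q}\big),
\]
which contains \eqref{g1}. Inserting this bound for $G$ and \eqref{H} into the second
inequality of \eqref{X}, we get \eqref{g2} with $\alpha=\min\{\frac1{q'},\frac{q-r}{pq}\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\vartheta_i:=\chi(1-\eta^m)$, where $\eta$ corresponds to $\delta=2^{-i}$. Then
$\vartheta_i=1$ near $K$. Also $\vartheta_i=0$ outside $E_1$, and $|E_1|\le2^{-i}$, so
$\vartheta_i\to0$ a.e. Near $\supp\chi$ we have $\eta=(1-\Psi)_+$, and hence
\[
|\n\vartheta_i|\le|\n\chi|\one_{E_1}+m\eta^{m-1}|\n\Psi|,\qquad
|\partial_t\vartheta_i|\le|\chi_t|\one_{E_1}+m\eta^{m-1}|\Psi_t|.
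\]
Under our assumptions $Y$ and $Z$ are bounded independently of $i$. So \eqref{small}
follows from \eqref{g2} and the absolute continuity of the integral. Finally,
$|\n\Psi|^p\le\g\ell^{q+1-p}\le\g\ell^q$ by \eqref{dpsi} and \eqref{ell}, so
$\n\vartheta_i\to0$ in $L^p$.
\end{proof}

We turn to the structure of diffuse measures. Note that $s'=\frac q{p-1}$. Call a finite
measure $\sigma\ge0$ \emph{dominated} if there are $h_1\in L^q(\R^{N+1})$ and
$h_2\in L^{s'}(\R^{N+1})$ such that
\begin{equation}\label{dom}
\int\varphi\,d\sigma\le\iint(h_1\varphi_t+h_2J\varphi),\qquad0\le\varphi\in C_c^\infty(\R^{N+1}).
\end{equation}
We shall use the minimax theorem \cite{Fan} in the following form. Let $\mathcal X$ be a
compact convex set, $\mathcal Y$ a convex set, and let $F$ be affine in each variable
and continuous in the first. Then
$\max_{\mathcal X}\inf_{\mathcal Y}F=\inf_{\mathcal Y}\max_{\mathcal X}F$.

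\begin{lemma}\label{dual}
{\rm(a)} If \eqref{dom} holds, $0<\rho\le1$, $k>0$ and $z'\in Q^k_\rho(z)$, then
\[
\rho^{-N}\sigma(Q^k_\rho(z))\le\g\big(Mh_1(z')+k^{2-p}Mh_2(z')\big).
\]
{\rm(b)} If $\nu\ge0$ is finite and diffuse and $\eps>0$, there is a Borel function
$0\le\theta\le1$ such that $\theta\nu$ is dominated and $\int(1-\theta)\,d\nu<\eps$.
\end{lemma}

\begin{proof}
(a) Let $z=0$ and $\tau=k^{2-p}\rho^p$. Use \eqref{dom} with
$\varphi=\chi_1(x/\rho)\chi_2(t/\tau)$, where $\chi_1,\chi_2\ge0$ are fixed bump
functions equal to $1$ on the unit balls. The first term on the right is at most
$\g\rho^NMh_1(z')$. Next, $J[\chi_1(\cdot/\rho)]=\rho^{-p}\kappa(\cdot/\rho)$ with
$\hat\kappa=(\rho^2+|\xi|^2)^{p/2}\hat\chi_1$. Since $p>1$, the derivatives of
$\hat\kappa$ up to order $N+1$ are bounded in $L^1$ uniformly in $\rho\le1$. So
$|\kappa(y)|\le\g(1+|y|)^{-N-1}$, and the second term is at most $\g\rho^{N-p}\tau Mh_2(z')$.

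(b) Let
\[
I_n:=\inf_{\varphi\ge0}\Big\{\int(1-\varphi)_+d\nu+2^n\|\varphi\|\Big\}\le\nu(\R^{N+1}),
\]
and choose $\varphi_n$ within $1/n$ of the infimum. Then $\sum\|\varphi_n\|<\infty$. On a
compact subset of $\{\sum\varphi_n=\infty\}$ the partial sums tend to infinity uniformly,
so that subset has zero capacity. As $\nu$ is diffuse, $\varphi_n\to0$ $\nu$-a.e.
Consequently $I_n\to\nu(\R^{N+1})$.

The expression in braces is the maximum of
\[
\int\theta(1-\varphi)\,d\nu+\iint(h_1\varphi_t+h_2J\varphi)
\]
over the weak$^*$ compact convex set of triples $(\theta,h_1,h_2)$ with
$\theta\in L^\infty(\nu)$, $0\le\theta\le1$ and $\|h_1\|_q,\|h_2\|_{s'}\le2^n$. By the
minimax theorem, for one such triple this quantity is at least $I_n$ for all
$\varphi\ge0$. Taking $\varphi=0$ gives $\int\theta\,d\nu\ge I_n$. Replacing $\varphi$ by
its large multiples gives \eqref{dom} for $\theta\nu$.
\end{proof}

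\begin{lemma}\label{sing}
Let $\nu\ge0$ be a finite measure on $\Om_T$. Its restriction to $\{V^\nu<\infty\}$ is
diffuse. Its restriction to $\{V^\nu=\infty\}$ is carried by a countable union of compact
subsets of $\Om_T$ of zero capacity.
\end{lemma}

\begin{proof}
We begin with two estimates for $\int\psi_jd\sigma$, where $E_j$ is any open set of finite
measure and $\sigma\ge0$ is finite. Let $\tilde d=\min\{d_j,\rho_j\}$ and let
$F\subset E_j$ be a Borel set. By Vitali's lemma, $F$ is covered by cylinders
$Q_i=Q^{k_j}_{a_i}(z_i)$ with $z_i\in F$ and $a_i=\tilde d(z_i)/2$, such that the
cylinders $Q_i'=Q^{k_j}_{a_i/5}(z_i)\subset E_j$ are disjoint. On $Q_i$ we have
$\psi_j\le(3a_i/\rho_j)^p$. Hence
\begin{equation}\label{W}
\int_F\psi_j\,d\sigma\le\g k_j^{q-1}\sum_i|Q_i'|\,a_i^{-N}\sigma(Q_i).
\end{equation}
If $\sigma\le\nu$ and $F=\{\tilde d>2R_j^\nu\}$, then $\sigma(Q_i)\le k_ja_i^N$ by
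\eqref{pot}. Outside $F$ we have $\psi_j\le(2R_j^\nu/\rho_j)^p$. Thus
\begin{equation}\label{W1}
\int\psi_j\,d\sigma\le\g k_j^q|E_j|+2^p\int(R_j^\nu/\rho_j)^pd\sigma .
\end{equation}
If $\sigma$ is dominated, then \eqref{W} with $F=E_j$ and Lemma \ref{dual}(a) give
\[
\int\psi_j\,d\sigma\le\g\iint_{E_j}\big(k_j^{q-1}Mh_1+k_j^{q+1-p}Mh_2\big).
\]
We sum over $j$ and use \eqref{ell} and H\"older's inequality. With
$\mathcal A=\sum_jk_j^q|E_j|$ the result is
\begin{equation}\label{W2}
\sum_j\int\psi_j\,d\sigma\le\g\big(\mathcal A^{\frac1{q'}}\|h_1\|_q+\mathcal A^{\frac1s}\|h_2\|_{s'}\big).
\end{equation}

To prove the first assertion, let $\capa(K)=0$ and let $\sigma$ be the restriction of
$\nu$ to $K\cap\{V^\nu\le n\}$. By Lemma \ref{chain} and \eqref{W1}, for every $j_0$,
\[
\varkappa\,\sigma(K)\le\sum_{j\le j_0}\int\psi_j\,d\sigma+\g\delta
+2^p\int\sum_{j>j_0}(R_j^\nu/\rho_j)^pd\sigma .
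\]
For fixed $j$, $\sup\psi_j\to0$ as $\delta\to0$, because $Q^{k_j}_{d_j(z)}(z)\subset E_j$.
Letting $\delta\to0$ and then $j_0\to\infty$ gives $\sigma(K)=0$. Since $n$ is arbitrary,
the first assertion follows.

Next we show that every dominated $\sigma$ vanishes on $\{V^\nu=\infty\}$. Fix $L\ge1$.
We define new sets $E_j$ and the sums $\Psi_j=\psi_1+\dots+\psi_j$ by induction, starting
from $\Psi_0=0$. Let $\mathcal F_j$ be the family of cylinders $Q=Q^{k_j}_\rho(z)$ with
\[
\rho\le\rho_j,\qquad\nu(Q)>k_j\rho^N,\qquad\Psi_{j-1}(z)\le L,
\]
and let $E_j$ be the union of the corresponding cylinders $Q^{k_j}_{2\rho}(z)$. On such a
$Q$ we have $\psi_j\ge(\rho/\rho_j)^p$. The half-length of $Q$ in time is at most
$k_j^{1-q}$. So by \eqref{dpsi}, on $Q$,
\[
\Psi_j\le L+1+\sum_{i<j}\Big(p\frac{\rho_j}{\rho_i}+\Big(\frac{k_i}{k_j}\Big)^{q-1}\Big)\le\g L .
\]
Furthermore $k_j^q|Q|=\g(\rho/\rho_j)^pk_j\rho^N\le\g\int_Q\psi_j\,d\nu$. Vitali's lemma
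now gives
\[
k_j^q|E_j|\le\g\int\psi_j\one_{\{\Psi_j\le\g L\}}\,d\nu,\qquad\text{hence}\qquad
\mathcal A\le\g L\,\nu(\Om_T).
\]
If $\sum_j\psi_j(z)\le L$, then every cylinder centred at $z$ which passes the test in
\eqref{pot} belongs to the corresponding $\mathcal F_j$. In that case
$V^\nu(z)\le\sum_j\psi_j(z)\le L$. So $\sum_j\psi_j>L$ on $\{V^\nu=\infty\}$, and
\eqref{W2} yields
\[
L\,\sigma(\{V^\nu=\infty\})\le C\big(L^{\frac1{q'}}+L^{\frac1s}\big)
\]
with $C$ independent of $L$. As $q',s>1$, we conclude that $\sigma(\{V^\nu=\infty\})=0$.

By Lemma \ref{dual}(b) the same holds for all finite diffuse $\sigma\ge0$. Among the
countable unions of compact subsets of $\Om_T$ of zero capacity, choose one of maximal
$\nu$-measure. The restriction of $\nu$ to its complement is diffuse, and so it vanishes
on $\{V^\nu=\infty\}$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
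Lemma \ref{sing} shows that (iii) and (iv) are equivalent, and (ii) contains (i).

Assume (i) and let $\capa(K)=0$. Using the functions $\vartheta_i$ of Proposition
\ref{key} in \eqref{dist}, we get $\int\vartheta_i\,d\mu\to0$. Hence
$|\mu(K)|\le|\mu|(U\setminus K)$ for all small neighbourhoods $U$ of $K$, and so
$\mu(K)=0$. The same applies to every compact subset of $K$. This proves (iii).

Assume (iii). Let $u_n$ be the regular solutions with data $\mu^{(n)}$. We claim that the
sequence $g(u_n)$ is uniformly integrable. Suppose first that $|\mu|$ is dominated, with
functions $h_1,h_2$. Then $|\mu|^{(n)}$ is dominated, with $h_1^{(n)},h_2^{(n)}$. Let
$\sigma_n=|\mu^{(n)}|\one_{\Om_T}dx\,dt\le|\mu|^{(n)}$, fix $\eps\in(0,1)$, and let $k$ be
so large that $2^{-N-2}\eps k>|\mu|(\Om_T)$. Then the radii $\rho>1$ play no role in the
set below, and Lemma \ref{dual}(a) gives
\[
\{\mathcal N_k\sigma_n>2^{-N-2}\eps k\}\subset
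\{\g Mh_1^{(n)}>\eps k\}\cup\{\g Mh_2^{(n)}>\eps k^{p-1}\}.
\]
The sequences $Mh_1^{(n)}$ and $Mh_2^{(n)}$ converge in $L^q$ and in $L^{q/(p-1)}$,
respectively. So the last integral in Lemma \ref{level} tends to $0$ as $L\to\infty$,
uniformly in $n$. Therefore the number
\[
d:=\lim_{L\to\infty}\sup_n\iint_{\{|u_n|>L\}}|u_n|^q\le|\mu|(\Om_T)
\]
satisfies $d\le\g\eps^{p/N}d$. Taking $\eps$ small, we get $d=0$.

For a general diffuse $\mu$, Lemma \ref{dual}(b) provides $\tilde\mu=\theta\mu$ with
$|\tilde\mu|$ dominated and $|\mu-\tilde\mu|(\Om_T)<\eps$. By \eqref{kato}, the
corresponding regular solutions satisfy $\|g(u_n)-g(\tilde u_n)\|_{L^1}<\eps$ for all $n$.
The claim follows.

Along any subsequence given by Lemma \ref{comp} we now have $g(u_n)\to g(u)$ in
$L^1(\Om_T)$. Also $\iint_{\Om_T}\theta\mu^{(n)}\to\int\theta\,d\mu$ for
$\theta\in C^1_c(\Om\times[0,T))$, by dominated convergence. Hence $u$ solves the
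Cauchy--Dirichlet problem, and (ii) holds.

Finally, let $\mu$ be arbitrary. Let $\mu_d$ and $\mu_s$ be its restrictions to
$\{V^{|\mu|}<\infty\}$ and $\{V^{|\mu|}=\infty\}$, and let $u_n,v_n$ be the regular
solutions with data $\mu^{(n)},\mu_d^{(n)}$. By Lemma \ref{comp}, $(u_n)$ is relatively
compact in $L^1$. Pass to any subsequence along which the conclusions of that lemma hold
for both sequences, with limits $u$ and $v$. Since $\mu_d$ is diffuse, $v$ solves the
Cauchy--Dirichlet problem with datum $\mu_d$.

Given $\eps>0$, Lemma \ref{sing} provides a compact $K\subset\Om_T$ with $\capa(K)=0$ and
$|\mu_s|(\Om_T\setminus K)<\eps$. Use \eqref{kato} with $\theta=1-\vartheta_i$ and let
$n\to\infty$. By Fatou's lemma,
\[
\iint|g(u)-g(v)|(1-\vartheta_i)\le\eps
+\iint\big\{|u-v||\partial_t\vartheta_i|+|A(\n u)-A(\n v)||\n\vartheta_i|\big\}.
\]
Both $u$ and $v$ satisfy \eqref{small}. Letting $i\to\infty$ and then $\eps\to0$, we
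obtain $u=v$.
\end{proof}

\section{Proof of Theorem \ref{rem}}\label{s3}

Let $u$ be a weak solution in an open set $D$. Mollifying the equation in $x$ and $t$ and
multiplying by $S'$ of the mollified solution, we obtain in the limit
\begin{equation}\label{sub}
\iint\big\{S''(u)A(\n u)\cdot\n u\,\theta+S'(u)g(u)\theta+S'(u)A(\n u)\cdot\n\theta-S(u)\theta_t\big\}\le0 .
\end{equation}
This holds for all Lipschitz $\theta\ge0$ with compact support in $D$, and all convex
$S\in C^2(\R)$ with $S(0)=0$ and $S',S''$ bounded. In particular, $u$ is admissible in $D$
with $\Lambda=0$. The next lemma recovers the energy class from \eqref{sub}.

\begin{lemma}\label{energy}
Let $|u|^q$ and $|\n u|^{p-1}$ be in $L^1_{loc}(D)$, and let \eqref{sub} hold in $D$ for
all such $S$ and $\theta$. Then, for $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$,
\[
\iint\big(|\n u|^p+|u|^{q+1}\big)\chi^m\le\g\iint_{\supp\chi}|u| .
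\]
\end{lemma}

\begin{proof}
Take $S=nS_n$ with $n\ge1$, and $\theta=\chi^m$. Put $\beta=S'(u)$ and $\beta'=S''(u)$. Then
\[
|\beta|\le\min\{|u|,n\},\qquad S(u)\le|u||\beta|,\qquad\frac{|\beta|}{\beta'}\le\g(1+|u|)^{1+\lambda}.
\]
By \eqref{sub} and Young's inequality,
\[
\iint\big(\beta'|\n u|^p+|\beta||u|^q\big)\chi^m
\le\g\iint|\beta|\big(|u|\chi^{m-1}+(1+|u|)^r\chi^{m-p}\big),
\]
and all the integrals are finite. By \eqref{par} and Young's inequality again, the right
hand side is at most $\frac12\iint|\beta||u|^q\chi^m+\g\iint_{\supp\chi}|u|$. As
$n\to\infty$, we have $\beta\to\lambda u$ and $\beta'\to\lambda$. Fatou's lemma completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rem}]
Let $\capa(K)=0$ and let $u$ be a weak solution in $\Om_T\setminus K$. Take $U$, $\zeta$
and $\eta$ as in \eqref{eta}. Use \eqref{sub} with $S=S_k$ and $\theta=\eta^m$, drop the
first term, and let $k\to0$. Together with \eqref{g1}, where now $Z=0$, this gives
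\[
Y=\iint|u|^q\eta^m\le\g\iint\big(|u||\eta_t|+|\n u|^{p-1}|\n\eta|\big)\eta^{m-1}
\le\g\big(1+Y^{\frac{\max\{1,r\}}q}\big).
\]
Since $Y$ is finite and $\max\{1,r\}<q$, we get $Y\le\g$. By \eqref{g1} also
$\iint S_1''(u)|\n u|^p\eta^m\le\g$. Along $\delta=2^{-i}$ we have $\eta\to\zeta$ a.e., so
\[
\iint\big(|u|^q+S_1''(u)|\n u|^p\big)\zeta^m<\infty .
\]
By Young's inequality, $|\n u|^{p-1}\le S_1''(u)|\n u|^p+\g(1+|u|)^r$. Hence $|u|^q$ and
$|\n u|^{p-1}$ are locally integrable in all of $\Om_T$, and Proposition \ref{key} applies
to $u$.

Let $\theta\ge0$ be Lipschitz with compact support in $\Om_T$. Use \eqref{sub} with the test
function $\theta(1-\vartheta_i)$ and let $i\to\infty$. By \eqref{small} and Fatou's lemma,
\eqref{sub} holds in $\Om_T$. The choices $S(v)=\pm v$ give \eqref{dist} with $\mu=0$. By
Lemma \ref{energy}, $|\n u|^p$ and $|u|^{q+1}$ are locally integrable in $\Om_T$. Finally,
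\[
\n\big((1-\vartheta_i)T_ku\big)=(1-\vartheta_i)\n T_ku-T_ku\,\n\vartheta_i .
\]
Letting $i\to\infty$ and then $k\to\infty$ shows that $\n u$ is the distributional gradient
of $u$ in $\Om_T$. Thus $u$ is a weak solution in $\Om_T$.

Conversely, let $\capa(K)>0$. By \eqref{cap}, $\min_K\varphi\le1/\capa(K)$ whenever
$\varphi\ge0$ and $\|\varphi\|\le1$. By the minimax theorem there is a probability measure
$\sigma$ on $K$ with
\[
\int\varphi\,d\sigma\le\frac{\|\varphi\|}{\capa(K)}\qquad\text{for all }\varphi\ge0 .
\]
This measure is diffuse. By Theorem \ref{main}, a subsequence of the regular solutions $u_n$
with data $\sigma^{(n)}$ converges in $L^1$ to a solution $u$ of \eqref{eq} with $\mu=\sigma$.
On every open $D\Subset\Om_T\setminus K$ the functions $u_n$ are weak solutions for large $n$,
so Lemma \ref{energy} bounds their energies locally uniformly. Hence $u$ is a weak solution in
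$\Om_T\setminus K$. It is not a weak solution in $\Om_T$, because it satisfies \eqref{dist}
with $\mu=\sigma\ne0$.
\end{proof}

\end{document}
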